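# Universality of the magnetization and susceptibility exponents in non-integrable two-dimensional Ising models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the square-lattice Ising model with a weak, finite-range, square-symmetric, even perturbation of either sign. On both sides of the critical point, its spin correlations agree with those of the nearest-neighbour model up to a change of temperature, a normalization of the spin, and a power-law error. Hence the magnetization exponent is 1/8, the susceptibility exponent is 7/4, and the susceptibility amplitude ratio and the massive scaling functions are universal.

## 1. Results

Put spins $\sigma_x=\pm1$ on the faces of $\mathbb Z^2$, naming each face by its lower-left vertex. Let $\Phi$ be a real function of finitely many spins, invariant under $\sigma\mapsto-\sigma$ and under the eight lattice symmetries fixing the face $0$. On the torus of side $N$, give $\sigma$ the weight
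$$\exp\Big(\beta\sum_{x\sim y}\sigma_x\sigma_y+\beta\lambda\sum_x\Phi(\sigma_{x+\cdot})\Big).$$

Let $\langle\cdot\rangle_\beta$ be any limit point of these measures along $N=L^k$, where $L$ is a large integer fixed in the proof. At the critical point $\beta_c$ constructed below, we follow [GGM] and take any limit point of these states as $\beta\to\beta_c$.

Write $\sigma_A=\prod_{a\in A}\sigma_a$, and let dist denote sup-norm distance. A superscript $0$ refers to $\lambda=0$. Thus $\beta_c^0=\frac12\log(1+\sqrt2)$. The dual $b^*$ of an inverse temperature $b$ is defined by $\tanh b^*=e^{-2b}$.

**Theorem.** There are $\lambda_0>0$ and $\theta\in(0,1)$ such that for $|\lambda|\le\lambda_0$ there exist

- a number $\beta_c$ and an open interval $I\ni\beta_c$,
- a real-analytic function $b$ on $I$ with $b(\beta_c)=\beta_c^0$ and $b'>0$,
- a bounded function $Z:I\to(0,\infty)$, continuous at $\beta_c$,

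with the following property. For every even $n$ there are $r_n,C_n$ such that, for all $\beta\in I$ and every set $A$ of $n$ faces at mutual distances at least $r\ge r_n$,
$$\Big|\langle\sigma_A\rangle_\beta-Z(\beta)^n\langle\sigma_A\rangle^0_{b}\Big|\le \frac{C_n\,\langle\sigma_A\rangle^0_{\max(b,b^*)}}{r^{\theta}\,(1+r|\beta-\beta_c|)^{3}},\qquad b=b(\beta). \tag{1}$$

Define the magnetization and the susceptibility by
$$\mathsf M(\beta)^2=\lim_{x\to\infty}\langle\sigma_0\sigma_x\rangle_\beta,\qquad \chi(\beta)=\sum_x\big(\langle\sigma_0\sigma_x\rangle_\beta-\mathsf M(\beta)^2\big).$$
For ferromagnetic pair interactions, every translation-invariant Gibbs state is a mixture of the plus and minus states [R]. In that case these are the usual quantities of the plus state.

**Corollary.** Let $|\lambda|\le\lambda_0$.

1. $\mathsf M(\beta)=0$ for $\beta<\beta_c$ in $I$, and $\mathsf M(\beta)\sim B(\beta-\beta_c)^{1/8}$ as $\beta\downarrow\beta_c$, with $B>0$.
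2. $\chi(\beta)=Z(\beta)^2\chi^0(b(\beta))+O(|\beta-\beta_c|^{-7/4+\theta})$. Hence $\chi\sim C_\pm|\beta-\beta_c|^{-7/4}$ above and below the critical temperature, with the nearest-neighbour ratio $C_+/C_-=37.69\ldots$ of [WMTB].
3. Let $S_n(\tau;x_1,\dots,x_n)$ be the nearest-neighbour massive scaling limit [WMTB, PT], that is, the limit of $\epsilon^{-n/8}\langle\prod_i\sigma_{\lfloor x_i/\epsilon\rfloor}\rangle^0_b$ as $\epsilon\to0$ and $(b-\beta_c^0)/\epsilon\to\tau\neq0$. Wherever that limit is defined,
$$\epsilon^{-n/8}\Big\langle\prod_i\sigma_{\lfloor x_i/\epsilon\rfloor}\Big\rangle_{\beta_c+\epsilon\tau}\longrightarrow Z(\beta_c)^n\,S_n\big(b'(\beta_c)\tau;x_1,\dots,x_n\big).$$
In particular, the Painlevé III two-point functions are universal.
4. $\langle\sigma_0\sigma_x\rangle_{\beta_c}\sim C|x|^{-1/4}$ with $C>0$.

### Previous results

For $\lambda=0$ these asymptotics are classical [Y, WMTB, PT]; see [CHI] for the critical correlations. Chelkak, Izyurov and Mahfouf [CIM] proved universality of the massive two-point function among the integrable $Z$-invariant models on isoradial graphs.

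For non-integrable perturbations, Pinson and Spencer [Sp] and Giuliani, Greenblatt and Mastropietro [GGM] proved universality of energy correlations. Later work treats energy correlations on cylinders [AGG] and boundary spins [ADTW, CGG]. Bulk spins are harder because they are non-local in the fermions. Their scaling limit is Open Problem 2 in Giuliani's survey [G].

The preprint arXiv:2601.10749 proposes a closed formula for one next-nearest-neighbour model; I know of no rigorous justification of it. I also recall a 2026 announcement by OpenAI of universality of bulk spin correlations exactly at criticality. I could not confirm or consult it, and I claim no priority for the case $\beta=\beta_c$.

**The new results are the estimate (1), uniform in temperature and distance, and parts 1–3 of the Corollary.** Small $\lambda$ and square symmetry are needed in the proof, and $\theta$ is not optimized.

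### The idea

Chelkak, Izyurov and Kytölä [CIK] show that the odd local fields of the critical nearest-neighbour model are generated from the spin by fermion modes. There is only one zero mode, because the coefficient of $z^{-1/2}$ in the Laurent expansion of a discrete holomorphic spinor lies on a real line. Their tool is Smirnov's discrete primitive $\operatorname{Im}\int F^2dz$ [Sm], used as a residue pairing far from any boundary.

We turn this mechanism into an inequality for approximate solutions with arbitrary branch points (Lemma 1). Near a spin insertion, at most one fermion mode fails to contract under a change of scale. A non-constant even Grassmann monomial needs two independent modes, so it always contracts. The spin therefore acquires only a finite multiplicative renormalization.

The treatment of the bulk interaction follows the ideas of [Sp, GGM]. We implement it with finite-range polymer expansions [Br] and Chebyshev polynomials [Ba].

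## 2. Fermions in a gauge field

Identify $\mathbb Z^2$ with $\mathbb Z[i]$. A *field* is a family $u_{x,k}$, $k\in\mathbb Z$, with $u_{x,k+4}=-u_{x,k}$. It has one component for each half-edge from $x$ towards $x+i^k$, $0\le k\le3$.

A *gauge field* $s$ assigns a sign to each edge. Its *flux set* is the set of faces around which the product of signs is $-1$. Define
$$(\rho u)_{x,k}=u_{x,k+1},\qquad V=\rho+\rho^2+\rho^3,\qquad (J_su)_{x,k}=s_{x,x+i^k}\,u_{x+i^k,k+2},$$
$$K_{t,s}=V+tJ_s .$$
The operators $V$ and $J_s$ are real and antisymmetric, and $J_s$ is orthogonal.

Let $P$ project, at each vertex, onto the plane of vectors $u_k=\operatorname{Re}(Fe^{3\pi ik/4})$, $F\in\mathbb C$. Put $Q=1-P$ and $t_c=\sqrt2-1$. Diagonalizing $\rho$ gives
$$V=\rho^2(t_c^{-1}Q-t_cP). \tag{2}$$

Let $\phi$ be a Grassmann field, and set $E_e=\phi_{x,k}\phi_{x+i^k,k+2}$ for $e=\{x,x+i^k\}$. We use two classical facts [Sa, GGM, CCK].

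First, on the torus,
$$\int d\phi\,\exp\Big(\tfrac12\phi V\phi+\sum_ey_eE_e\Big)=\sum_{\gamma\text{ even}}\pm\prod_{e\in\gamma}y_e. \tag{3}$$
The sum is over edge sets with all degrees even. The sign depends only on the mod 2 homology class of $\gamma$, and is $+$ for the trivial class.

Second, for $s\equiv1$ the Fourier symbol satisfies $\det\hat K_{t_c}(\xi)=4t_c^2(2-\cos\xi_1-\cos\xi_2)$. The kernel of $\hat K_{t_c}(0)$ is the range of $P$, so
$$\|\hat K_{t_c}(\xi)^{-1}\|\le C/|\xi|,\qquad \xi\in[-\pi,\pi]^2. \tag{4}$$

The quantity $\Phi(\sigma_{x+\cdot})-\Phi(+)$ is a function $\varphi_x(\gamma)$ of the domain walls $\gamma$ in a square centred at the face $x$. Set $\varphi_x(\gamma)=0$ when $\gamma$ is not a wall configuration in that square. Define
$$\mathcal F(q)=\sum_\gamma e^{\beta\lambda\sum_x\varphi_x(\gamma)}\prod_{e\in\gamma}q_e\prod_{e\notin\gamma}(1-q_e), \tag{5}$$
summing over all edge sets. If $q_e^2=0$, multiplication by $\prod_e(1+q_e)$ removes the last product.

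Introduce three small parameters $m,\alpha_1,\alpha_2$, and set
$$t=t_c-m,\qquad e^{-2\beta}=t_c+\frac{\alpha_1-m}{1+\alpha_2},\qquad q_e=(1+\alpha_2)e^{-2\beta}s_eE_e. \tag{6}$$
Let $\mathcal S(A)$ consist of representatives of the four gauge classes with flux set $A$. Summing over $\mathcal S(A)$ removes the non-trivial homology classes in (3). For the walls $\gamma$ of $\sigma$ we have $\prod_{e\in\gamma}s_e=\sigma_A$. Rescaling $\phi$ by $\sqrt{1+\alpha_2}$ therefore gives
$$\langle\sigma_A\rangle_{\beta,N}=\frac{\sum_{s\in\mathcal S(A)}\Xi(s)}{\sum_{s\in\mathcal S(\emptyset)}\Xi(s)},\qquad
\Xi(s)=\int d\phi\;e^{\frac12\phi K_{t,s}\phi}\Big[e^{\frac12\phi(\alpha_1J_s+\alpha_2K_{t_c,s})\phi}\mathcal F(q)\Big]. \tag{7}$$
We call the bracket the *interaction*.

**Face identities.** Write $K=K_{t,s}$ and $u^\pm=u\pm tJ_su$. Since $(Vu)_k-(Vu)_{k+1}=u_k+u_{k+1}$,
$$u^+_{x,k}+u^-_{x,k+1}=(Ku)_{x,k}-(Ku)_{x,k+1}. \tag{8}$$
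For a face $x_0$, let $x_{k+1}=x_k+i^k$, and put
$$y_k=u_{x_k,k},\qquad y_k'=(J_su)_{x_k,k},\qquad s_k=s_{x_k,x_{k+1}}.$$
Then
$$c_k:=u^+_{x_k,k}=y_k+ty_k',\qquad u^-_{x_{k+1},k+2}=s_k(y_k'+ty_k),\qquad c_4=-c_0. \tag{9}$$

## 3. There is only one singular mode

**Lemma 1.** There are a constant $C$ and a function $\omega$ tending to $0$ at infinity with the following property. Let $s$ be any gauge field on $\mathbb Z^2$, let $K=K_{t_c,s}$, and let $1\le\ell\le R$. Let $u^1,u^2$ be real, finitely supported fields with $\|u^i\|_2^2\le R$ and $\|Ku^i\|_2^2\le1/R$. Consider the combinations $u=u^1\cos\alpha+u^2\sin\alpha$.

(a) Every such $u$ satisfies $\sum_{|x|\le\ell}|u_x|^2\le C\ell$.

(b) Some such $u$ satisfies $\sum_{|x|\le\ell}|u_x|^2\le\omega(R/\ell)\,\ell$.

*Proof.* Put
$$g(x)=\Big(\sum_{i,\,|y-x|\le2}|u^i_y|\Big)\Big(\sum_{i,\,|y-x|\le2}|(Ku^i)_y|\Big),\qquad \mu_u=|Qu|^2+g.$$
Then $\sum g\le C$ and $|Ku|^2\le Cg$.

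Consider the antisymmetric edge function
$$v(x,x+i^k)=u_{x+i^k,k+2}^2-u_{x,k}^2,$$
which is Smirnov's form in these variables. Its divergence at $x$ is $|(J_su)_x|^2-|u_x|^2$. Use $t_cJ_su=Ku-Vu$ and (2) to get
$$\operatorname{div}v=(t_c^{-4}-1)|Qu|^2+O(g). \tag{10}$$
By (9), $(1-t_c^2)\,v(x_k,x_{k+1})=(u^-_{x_{k+1},k+2})^2-(u^+_{x_k,k})^2$. Summing around a face and using (8) gives
$$\operatorname{curl}v=O(g). \tag{11}$$
The total divergence is zero, so (10) implies $\sum\mu_u\le C$.

Write $(Pu)_{x,k}=\operatorname{Re}(Fe^{3\pi ik/4})$ and put $f_u(x)=i\bar F$. This is real-linear in $u$. By (2), $J_su=\rho^2Pu+O(\mu_u^{1/2})$ pointwise. Hence
$$\mathsf v(x):=v(x,x+1)-iv(x,x+i)=f_u(x)^2+O\big(|f_u|\mu_u^{1/2}+\mu_u\big)(x). \tag{12}$$

The components $v_0,v_1$ of $v$ satisfy
$$\Delta v_0=\nabla_0^+\operatorname{div}v-\nabla_1^-\operatorname{curl}v,\qquad \Delta v_1=\nabla_1^+\operatorname{div}v+\nabla_0^-\operatorname{curl}v,$$
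where $\nabla^\pm$ are forward and backward differences. The potential kernel of $\mathbb Z^2$ is $\frac1{2\pi}\log|x|+\text{const}+O(|x|^{-2})$. Convolving with it gives
$$\mathsf v(x)=\sum_{y\ne x}\frac{(\operatorname{div}v-i\operatorname{curl}v)(y)}{2\pi(x-y)}+O\Big(\sum_y\frac{\mu_u(y)}{1+|x-y|^2}\Big). \tag{13}$$
Together with (12), this yields
$$|u_x|^2\le C\sum_y\frac{\mu_u(y)}{1+|x-y|}. \tag{14}$$
Summing (14) proves (a).

For (b), let $\Lambda\ge10$ be an integer with $\Lambda^{2\Lambda+2}\le R/\ell$. The measure $\mu=\mu_{u^1}+\mu_{u^2}$ dominates every $\mu_u$ and has bounded mass. So for some $\varrho=\Lambda^{2i+1}\ell$ with $0\le i<\Lambda$, the annulus $\varrho/\Lambda<|y|\le\Lambda\varrho$ has $\mu$-mass at most $C/\Lambda$. By (a) and Cauchy–Schwarz,
$$\sum_{|y|\le\Lambda\varrho}g(y)\le C(\Lambda\varrho/R)^{1/2}\le C/\Lambda .$$
By averaging, there is a point $x$ with $\varrho\le|x|\le2\varrho$ and
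$$\sum_{|y|>\varrho/\Lambda}\frac{\mu(y)}{1+|x-y|}\le\frac C{\Lambda\varrho}.$$
In particular $\mu(x)\le C/(\Lambda\varrho)$, and $|f_u(x)|^2\le C/\varrho$ by (14).

In (13), replace $1/(x-y)$ by $1/x$ for $|y|\le\varrho/\Lambda$. Equations (10)–(12) then give, for every $\alpha$,
$$2\pi x\,f_u(x)^2=(t_c^{-4}-1)\sum_{|y|\le\varrho/\Lambda}|(Qu)_y|^2+O(\Lambda^{-1/2}).$$
Choose $\alpha$ so that $x^{1/2}f_u(x)$ is purely imaginary. This is one real linear condition. The left side is then non-positive, so the sum on the right is $O(\Lambda^{-1/2})$.

For this $u$, the disc $|y|\le\Lambda\varrho$ has $\mu_u$-mass $O(\Lambda^{-1/2})$. Summing (14) over $|x|\le\ell$ gives $C\ell\Lambda^{-1/2}$. ∎

## 4. A spectral gap on both sides

For $m>0$ put $\tilde K=K_{t,s}$.

For $m<0$, the operator $K=K_{t,s}$ can have very small eigenvalues. To remove them, add one coordinate $\psi_a$ at each vertex $a$ of the flux set $A$. Let $o_a$ be the field equal to $(-1,1,1,1)$ at $a$ and zero elsewhere. Define the antisymmetric operator
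$$\tilde K(u,\psi)=\Big(Ku+|m|^{1/2}\sum_a\psi_ao_a,\ \big(-|m|^{1/2}o_a\cdot u\big)_{a\in A}\Big).$$

**Lemma 2.** If $m\neq0$ is small and the points of $A$ are at distance at least $5$, then $\|\tilde K^{-1}\|\le C/|m|$, uniformly in $N$ and $s$.

*Proof.* For $m>0$, (2) gives $\|Ku\|\ge(t_c-t)\|u\|$; compare [Li].

Let $m<0$ and $\tilde K(u,\psi)=(f,f')$, with all vectors real. The right side of (8) does not involve $\psi$, except at $(x,k)=(a,0)$ with $a\in A$. There we use instead the identity
$$u^+_{a,0}-u^-_{a,1}=(Ku)_{a,0}+(Ku)_{a,1}-2o_a\cdot u=f_{a,0}+f_{a,1}+2|m|^{-1/2}f'_a.$$
On each face set $s_k'=s_k$, except that $s_3'=-s_3$ on faces in $A$. Then $\prod_ks_k'=1$ on every face, and (9) gives
$$y_k+ty_k'=c_k,\qquad y_k'+ty_k=-s_k'c_{k+1}+O(d). \tag{15}$$
Here $d$ is the sum of $|f|$ over the vertices of the face, plus $|m|^{-1/2}|f_a'|$ if the face is $a\in A$. Solving (15),
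$$-(1-t^2)^2\sum_ky_ky_k'=2t|c|^2+(1+t^2)\sum_ks_k'c_kc_{k+1}+O(d|c|+d^2). \tag{16}$$

Since $c_4=-c_0$, the form $\sum_k s'_kc_kc_{k+1}$ has eigenvalues $\pm1/\sqrt2$, each twice. Let $c^\perp$ be the component of $c$ in the positive eigenspace. We have $2t-(1+t^2)/\sqrt2\ge|m|$ for small $m<0$. The left side of (16) sums to zero over all faces, because $u\cdot J_su=0$. Thus
$$\sum_{\rm faces}\big(|m||c|^2+|c^\perp|^2\big)\le C\sum_{\rm faces}\big(d|c|+d^2\big). \tag{17}$$

*Claim.* For $a\in A$, the values of $u$ on the edges of the four faces around the vertex $a$ are bounded by $C\sum(|c^\perp|+d)$, the sum being over these four faces.

This is a finite-dimensional statement, stable under small changes of $t$. It suffices to show that at $t=t_c$, the relations (15) with $d=0$, together with $c^\perp=0$, force these values to vanish.

A vector in the negative eigenspace is determined by any two consecutive entries. So each of the four faces gives a linear isomorphism between the pairs of values of $u$ on its two edges at $a$.

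Suppose first that $s=s'=1$. Constant fields in the range of $P$ satisfy (15), and by (16) they have $c^\perp=0$. They take arbitrary values on any one edge. The four isomorphisms therefore compose to the identity.

In our situation, choose a gauge in which $s=1$ on the twelve edges except that $s_1=-1$ on the face $a$. On that face $s'=(1,-1,1,-1)$. Changing the signs of $c_2,c_3$ shows that its isomorphism is minus the previous one. The composition is now $-1$, so all the values vanish. This proves the claim.

The claim bounds $|c|$ on the face $a$. It also bounds $|m|^{1/2}|\psi_a|=\frac12|f_a-(Ku)_a|$. Young's inequality in (17) now gives
$$\sum_{\rm faces}\big(|m||c|^2+|c^\perp|^2\big)\le C\|(f,f')\|^2/|m|.$$
Finally $\sum|c|^2=(1+t^2)\|u\|^2$, so $\|(u,\psi)\|\le C\|(f,f')\|/|m|$. ∎

## 5. One renormalization step

Constants are chosen in this order: $\kappa$, then $L$ large, $c_*$ small, $h$ large, a large power $L_*$ of $L$, and finally $\lambda_0$ small. Constants $C$ may depend on $\kappa$ only. Constants $C'$ may depend on $\Phi$ and on all these choices except $\lambda_0$, and $C_n$ may also depend on $n$. Put $\theta=\log2/\log L$.

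Let $|m|\le c_*$, and let $j_*$ be the first $j$ with $|m|L^j>c_*$. Set $\ell_j=L^j$ for $j\le j_*$, and $\ell_{j+1}=L_*\ell_j$ for $j\ge j_*$. Steps $j\to j+1$ with $j<j_*$ are called *critical*.

### Norms

A $j$-block is a square of the grid of side $\ell_j$. A $j$-polymer $X$ is a finite connected union of $j$-blocks, where touching at a corner counts as adjacent. Its number of blocks is $|X|$. Put $\phi(f)=\sum f_{x,k}\phi_{x,k}$ and
$$|f|_j=h\,\ell_j^{1/2}\sum_B\|1_Bf\|_2,$$
$$\|F\|_j=\inf\Big\{\sum_\nu|a_\nu|\prod_i|f_{\nu,i}|_j\ :\ F=\sum_\nu a_\nu\prod_i\phi(f_{\nu,i})\Big\}.$$
This norm is submultiplicative and gauge invariant.

Let $\pi_SF$ collect the monomials of $F$ whose set of occupied blocks is exactly $S$. Then $\|F\|_j=\sum_S\|\pi_SF\|_j$, and the norm is also additive over degrees. For a family $U$ of even polynomials $U(X)$ supported on $j$-polymers $X$, set
$$\|U\|_{\kappa}=\sup_B\sum_{X\supset B}e^{\kappa|X|}\|U(X)\|_j .$$

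Suppose a linear map on test functions equals $T_1+T_2$, with $T_1$ of rank at most $d$. By anticommutativity, the induced map on polynomials of degree $k$ has norm at most
$$\sum_{i\le d}\binom ki\|T_1\|^i\|T_2\|^{k-i}. \tag{18}$$

### Cluster expansion

We use the following standard result; see [KP] and [D, Appendix B].

Let $G(X)$ be elements of a commutative Banach algebra. Let $\mathbb E$ be a unital linear map into another such algebra, which factorizes over disjoint polymers. Assume that $\mathbb E$ has norm at most $e^{\kappa_0|Y|}$ on functions of the $G(X)$ with $X\subset Y$. If $\|G\|_{2\kappa+\kappa_0+3}$ is small enough, then
$$\mathbb E\exp\sum_XG(X)=\exp\sum_Y\hat G(Y),\qquad \|\hat G-\mathbb EG\|_{2\kappa}\le C\|G\|_{2\kappa+\kappa_0+3}^2. \tag{19}$$
Each $\hat G(Y)$ is an absolutely convergent series involving only the $G(X)$ with $X\subset Y$. In particular it makes sense in the plane.

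One obtains (19) by expanding $\prod_X(1+(e^{G(X)}-1))$, grouping overlapping polymers, and taking the logarithm of the resulting hard-core gas. All estimates are by positive majorants, so they hold in a Banach algebra.

Apply (19) at scale $0$ to (5), viewed as a product Bernoulli expectation with parameters $q_e$. This writes the interaction as the exponential of a polymer family. That family consists of the explicit quadratic terms in (7), attached to vertices and edges, plus a family of $\|\cdot\|_{2\kappa}$-norm at most $C'|\lambda|$. The latter depends on $\phi$ and $s$ only through the products $s_eE_e$. It is analytic in $(\alpha_1,\alpha_2,m)$ in a fixed polydisc.

### The step

Put $\ell=\ell_{j+1}$. Choose an odd $k\in[\ell/32,\ell/16]$, and define an even polynomial $p$ of degree less than $\ell/2$ by
$$p(4\sin\alpha)=\Big(\frac{\sin k\alpha}{k\sin\alpha}\Big)^8 .$$
For $\mu\in[-4,4]$,
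$$0\le p(\mu)\le\min\big(1,\,C(1+\ell|\mu|)^{-8}\big),\qquad 1-p(\mu)^2\le C\ell|\mu|. \tag{20}$$
For $K=K_{t,s}$ put $\mathsf p=p(iK)$ and $\Gamma=-K^{-1}(1-\mathsf p^2)$. Both are polynomials in $K$, of range less than $\ell$. The identity $-K^{-1}=\Gamma+\mathsf p(-K^{-1})\mathsf p$ gives
$$\int d\phi\,e^{\frac12\phi K\phi}F(\phi)=\int d\eta\,e^{\frac12\eta K\eta}\,\mathbb E_\Gamma F(\mathsf p\eta+\zeta), \tag{21}$$
where $\zeta$ is a Gaussian Grassmann field of covariance $\Gamma$. By continuity, (21) also holds when $K$ is singular.

We norm polynomials in $(\eta,\zeta)$ as before, giving $\eta(f)+\zeta(f')$ the size $|f|_{j+1}+\|\Gamma\|^{1/2}\|f'\|_2$. By Gram's inequality, $\mathbb E_\Gamma$ has norm at most one.

Let $X^+$ consist of the $(j+1)$-blocks meeting $X$ and their neighbours. Cutting a walk that covers $X$ into pieces of $L$ steps shows that
$$|X^+|\le32(1+|X|/L). \tag{22}$$
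Given a family $U$, set
$$G(Y)=\sum_{X^+=Y}U(X)(\mathsf p\eta+\zeta),$$
and let $U'=\hat G$ be given by (19) with $\mathbb E=\mathbb E_\Gamma$. Factorization holds because $\Gamma$ has finite range. The polynomial $U'(Y)$ depends, gauge covariantly, only on $s$ in $Y$ and on the $U(X)$ with $X^+\subset Y$.

In critical steps we allow complex $m$. Write $\mathsf p^0$ for $\mathsf p$ at $m=0$. We require
$$\delta:=c_*L^{3/2}+L^{1/2}/h\le L^{-5}.$$

**Lemma 3.** One can fix $\kappa\ge10$ so that the following holds for large $L$, for any gauge field, in every critical step. If $F$ is even, has no constant term, and is supported on a $j$-polymer $X$, then
$$\|F(\mathsf p\eta+\zeta)\|\le e^{\kappa|X|/4}\|F\|_j,\qquad \|F(\mathsf p\eta+\zeta)-F(\mathsf p^0\eta)\|\le C\delta\, e^{\kappa|X|/4}\|F\|_j, \tag{23}$$
$$e^{\kappa|X^+|}\,\|F(\mathsf p\eta+\zeta)\|\le\tfrac1{40}\,e^{\kappa|X|}\,\|F\|_j. \tag{24}$$

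*Proof.* The operators $\mathsf p$ and $\Gamma$ are polynomials in $t$ of degree less than $\ell$. By (20), their norms for $t\in[0,1]$ are at most $1$ and $C\ell$. Bernstein's bound on the growth of polynomials off an interval extends these estimates, up to a constant, to $|m|\le1/\ell$. Cauchy's estimate then gives $\|\mathsf p-\mathsf p^0\|\le C|m|\ell\le Cc_*L$. Hence the map
$$f\mapsto\eta\big((\mathsf p-\mathsf p^0)f\big)+\zeta(f)$$
has norm at most $C\delta$, starting from $|\cdot|_j$.

Let $S$ be a square of side $k\ell_j$, with $k\le L$. We have $\|\mathsf p^0\|\le1$ and $\|K_{t_c,s}\mathsf p^0\|\le C/\ell$. Take any two real orthonormal fields, apply $\ell^{1/2}\mathsf p^0$, and multiply by a cutoff that equals $1$ on $S$ and varies on scale $\ell$. Up to a constant, the resulting fields satisfy the hypotheses of Lemma 1 with $R=\ell$. By the min–max principle, the two largest singular values of $1_S\mathsf p^0$ have squares at most
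$$Ck/L\qquad\text{and}\qquad C\omega(L/k)\,k/L .$$
So on test functions supported in $S$, the map $\mathsf p^0$ from $|\cdot|_j$ to $|\cdot|_{j+1}$ equals $T_1+T_2$, where
$$\operatorname{rank}T_1\le1,\qquad\|T_1\|\le C_0\sqrt k,\qquad\|T_2\|\le C_0\sqrt{k\,\omega(L/k)}, \tag{25}$$
and $C_0$ is absolute.

Apply (18) and (25) to each block separately. For large $L$ we have $\|T_2\|\le\frac14$. Even after adding to $T_2$ a map of norm $\frac14$, each block costs at most a factor $1+C_0$. Choose $\kappa\geq 10$ with $e^{\kappa/4}\ge1+C_0$. This proves the first bound in (23). The second follows from the Schwarz lemma, applied to complex multiples of the perturbation.

By (22) and (23), inequality (24) holds when $|X|>k_0$, with $k_0$ independent of $L$. If $|X|\le k_0$, apply (25) with $k=k_0$ to all of $X$. Every monomial has degree at least two, so (18) gives a factor that tends to zero as $L\to\infty$. ∎

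At most $9L^2$ blocks of scale $j$ lie in or next to a given $(j+1)$-block. Therefore (22) and (23) give
$$\|G\|_{2\kappa+3}\le CL^2\|U\|_{\kappa/2}, \tag{26}$$
and the step is defined when $\|U\|_{\kappa/2}$ is small.

## 6. The bulk flow

In this section we work in the plane with $s\equiv1$, and all steps are critical. The substitutions
$$\phi_{x,k}\mapsto\phi_{ix,k+1},\qquad \phi_{x,k}\mapsto i\phi_{\bar x,-k}$$
preserve $\phi V\phi$ and permute the $E_e$.

Let $\mathcal W_j$ be the space of even formal series $W$ without constant term that are invariant under these substitutions and under all translations, with norm
$$\|W\|_j=\sum_{S\ni B_0}e^{\kappa|X(S)|}\|\pi_SW\|_j<\infty .$$
Here $B_0$ is a fixed block and $X(S)$ is a smallest polymer containing $S$. We choose $X(S)$ inside the bounding rectangle of $S$, covariantly under block translations.

The family $\mathbf W(X)=\sum_{X(S)=X}\pi_SW$ satisfies $\|\mathbf W\|_{\kappa/2}\le\|W\|_j$. Define $\mathcal R_{j,m}W$ as the non-constant part of $\sum_Y\mathbf W'(Y)$.

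This series is again invariant. Indeed, by locality and (19), each of its coefficients is the large-torus limit of the corresponding coefficient of $\log\mathbb E_\Gamma e^{W(\mathsf p\eta+\zeta)}$, with $W$ periodized. That expression does not refer to blocks.

Put $\mathcal T_jW=W(\mathsf p^0\eta)$. By (19), (23) and (26),
$$\|\mathcal R_{j,m}W-\mathcal T_jW\|_{j+1}\le C\delta L^2\|W\|_j+CL^4\|W\|_j^2. \tag{27}$$

### Two running couplings

Let $\frac12\phi w\phi$ be the quadratic part of $W$. Averaging the first argument of $w$ over a block and using Cauchy–Schwarz gives
$$\sum_xe^{\kappa\,{\rm dist}(0,x)/\ell_j}\|w(0,x)\|\le Ch^{-2}\ell_j^{-1}\|W\|_j. \tag{28}$$

Rotation invariance makes $\hat w(0)$ commute with $\rho$, hence with $P$. By antisymmetry, $P\hat w(0)P$ is a multiple of $\rho^2P$.

The matrix $P\partial_1\hat w(0)P$ is symmetric. By reflection invariance, it anticommutes with the reflection $u_k\mapsto u_{-k}$ of the range of $P$. Such matrices form a line. Rotation invariance determines $P\partial_2\hat w(0)P$ from it.

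Consequently there are unique numbers $\nu_j(W)$ and $z_j(W)$ with
$$h^2P\hat w(\xi)P=P\big(\ell_j^{-1}\nu_j\hat J(\xi)+z_j\hat K_{t_c}(\xi)\big)P+O(|\xi|^2).$$
By (28), $|\nu_j|+|z_j|\le C\|W\|_j$.

**Lemma 4.** We have $\nu_{j+1}(\mathcal T_jW)=L\nu_j(W)$ and $z_{j+1}(\mathcal T_jW)=z_j(W)$. Moreover,
$$\|\mathcal T_jW\|_{j+1}\le C\big(L|\nu_j|+|z_j|+L^{-1}\|W\|_j\big).$$

*Proof.* Write $\ell=\ell_{j+1}$, $\mathsf p=\mathsf p^0$ and $K=K_{t_c}$. The polynomial $\mathsf p-1$ is divisible by $K^2$, so $P(\hat{\mathsf p}-1)P=O(|\xi|^2)$. Both $Q\hat{\mathsf p}P$ and $Q\hat wP$ vanish at $\xi=0$. This gives the two identities.

By (4) and (20),
$$\|\hat{\mathsf p}\|\le C(1+\ell|\xi|)^{-8},\qquad \|\hat K\hat{\mathsf p}\|+\|Q\hat{\mathsf p}\|\le C\ell^{-1}(1+\ell|\xi|)^{-7}. \tag{29}$$

*Degree two.* For a translation-invariant kernel $v$ and $(j+1)$-blocks $B,B'$, expansion in plane waves gives
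$$\|\phi1_Bv1_{B'}\phi\|_{j+1}\le Ch^2\ell^3\int\|\hat v(\xi)\|\,d\xi. \tag{30}$$
Taylor's formula and (28) give
$$h^2\|P\hat wP\|\le C\big(\ell_j^{-1}|\nu_j|+|z_j||\xi|+\ell_j|\xi|^2\|W\|_j\big),$$
$$h^2\big(\|P\hat wQ\|+\|Q\hat wP\|\big)\le C|\xi|\|W\|_j,\qquad h^2\|Q\hat wQ\|\le C\|W\|_j .$$
Insert these and (29) into (30), with $v=\mathsf pw\mathsf p$. This gives the required bound for each pair of blocks.

If the block indices are at distance $k\ge4$, only entries of $w$ of range at least $(k-2)\ell$ contribute. Then (28) and (30) give the bound $CLe^{-\kappa(k-2)L}\|W\|_j$. The weighted sum over all these pairs is at most $CL^{-1}\|W\|_j$.

*Degree at least four.* Let $k=|X(S)|$ and let $x_0$ be a site in $S$. On test functions supported in $S$, put
$$T_1f=\mathsf p\Big(\delta_{x_0}P\sum_xf_x\Big),\qquad T_2=\mathsf p-T_1 .$$
The rank of $T_1$ is at most two. For $k\le L$, Plancherel's identity and (29) give $\|T_1\|\le CL^{-1/2}$ and $\|T_2\|\le CkL^{-3/2}$, as maps from $|\cdot|_j$ to $|\cdot|_{j+1}$. By (18), each monomial gains a factor $Ck^2L^{-4}$.

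For $k>L$ the same bound holds, because $\mathsf p$ itself has norm at most $CL^{-1/2}$ between these spaces. Summing as in (26) gives $CL^{-2}\|W\|_j$. ∎

The planar version of the initial family in Section 5 defines an element $W_0\in\mathcal W_0$. Put $W_{j+1}=\mathcal R_{j,m}W_j$.

**Proposition 5.** There are analytic functions $\alpha_1(m),\alpha_2(m)$ on $|m|\le c_*$, real for real $m$ and bounded by $C'|\lambda|$, for which
$$\|W_j\|_j\le C'|\lambda|2^{-j}\qquad\text{for all }j\le j_* .$$

*Proof.* Let $\mathsf p$ be the operator $\mathsf p^0$ of the step $j-1\to j$, or the identity if $j=0$. Put
$$M_j=\frac{\phi\,\mathsf pJ\mathsf p\,\phi}{2h^2\ell_j},\qquad H_j=\frac{\phi\,\mathsf pK_{t_c}\mathsf p\,\phi}{2h^2}.$$
By (29) and (30), both have norm at most $C$. Their couplings $(\nu_j,z_j)$ are $(1,0)$ and $(0,1)$.

Write $W=\nu M_j+zH_j+R$, where $R$ has zero couplings, and use the norm
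$$[W]=\max\big(|\nu|,\,|z|,\,L^{-2}\|R\|_j\big).$$
For large $L$, Lemma 4 and (27) give
$$\mathcal R_{j,m}W=(L\nu,z,0)+\mathcal N_j(m,W),\qquad[\mathcal N_j(m,W)]\le\tfrac1{100}[W]. \tag{31}$$
This holds for $|m|\le c_*/\ell_j$, on a ball of radius independent of $j$. The map $\mathcal N_j$ is analytic. On half the ball, Cauchy's estimate shows that it is $\frac1{50}$-Lipschitz in $W$, and that $[\partial_m\mathcal N_j(0,W)]\le C'\ell_j[W]$.

Initially $(\nu_0,z_0)=h^2(\alpha_1,\alpha_2)+O(\lambda)$. By the inverse function theorem we may use $(\nu_0,z_0,m)$ as parameters. Then $R_0=\Psi(\nu_0,z_0,m)$, where $\Psi$ and its first derivatives are $O(\lambda)$.

*Step 1: the critical trajectory.* At $m=0$, consider the equations
$$\nu_j=-\sum_{i\ge j}L^{j-i-1}\mathcal N_i^\nu,\qquad z_j=-\sum_{i\ge j}\mathcal N_i^z,\qquad R_{j+1}=\mathcal N_j^R,\qquad R_0=\Psi(\nu_0,z_0,0),$$
where $\mathcal N_i=\mathcal N_i(0,W_i)$. They define a contraction in the norm $\sup_j2^j[W_j]$. The fixed point is a real trajectory $W_j^*$ with $[W_j^*]\le C'|\lambda|2^{-j}$.

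*Step 2: its derivative.* Put $\mathcal M_j=\partial_W\mathcal N_j\,\dot W_j+\partial_m\mathcal N_j$, with derivatives evaluated at $(0,W_j^*)$. Consider
$$\dot\nu_j=-\sum_{i\ge j}L^{j-i-1}\mathcal M_i^\nu,\qquad \dot z_j=\sum_{i<j}\mathcal M_i^z,\qquad\dot R_{j+1}=\mathcal M_j^R,\qquad \dot R_0=\partial_\nu\Psi\,\dot\nu_0+\partial_m\Psi .$$
This is a contraction in the norm $\sup_j(2/L)^j[\dot W_j]$, with source $O(\lambda)$. Its fixed point solves the linearized flow and satisfies $[\dot W_j]\le C'|\lambda|(L/2)^j$.

*Step 3: non-zero mass.* Choose $\nu_0=\nu_0^*+m\dot\nu_0$ and $z_0=z_0^*$. This defines $\alpha_1(m)$ and $\alpha_2(m)$. The resulting trajectory has value $W_j^*$ and derivative $\dot W_j$ at $m=0$.

Let $\Sigma_j=\sup_{|m|\le c_*/\ell_j}[W_j(m)]$. By (31), $W_{j+1}$ is analytic and bounded by $2L\Sigma_j$ on this disc. On the disc that is $L$ times smaller, its Taylor terms of order at least two sum to at most $4\Sigma_j/L$. Hence
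$$\Sigma_{j+1}\le C'|\lambda|2^{-j}+4\Sigma_j/L .$$
Since $\Sigma_0\le C'|\lambda|$, induction gives $\Sigma_j\le C'|\lambda|2^{-j}$. The bound $2L\Sigma_{j-1}$ covers the last index $j=j_*$. ∎

From now on $m$ is real and $\alpha_i=\alpha_i(m)$. By (6), $\frac{d}{dm}e^{-2\beta}=-1+O(\lambda)$ near $m=0$. So $m$ is an analytic increasing function of $\beta$ on an interval $I$. Define $\beta_c$ by $m=0$, and define $b(\beta)$ by $e^{-2b}=t_c-m$.

## 7. The flow near the spins

Fix $m\ne0$, a torus with $N\gg1/|m|$, and $s\in\mathcal S(A)$. Here $A$ is empty or as in the Theorem.

Call a polymer $X$ *short* if it lies in a rectangle with sides at most $N/4$, and *long* otherwise. For short $X$, let $\square X$ be its bounding rectangle. Call $X$ *good* if it is short and $\square X\cap A=\emptyset$, and *bad* otherwise.

If $X$ is good, then $s_{xy}=g_xg_y$ on $\square X$ for signs $g_x$, which are unique up to a global sign. So $F^s(\phi)=F(g\phi)$ is well defined for even $F$ supported on $X$.

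For any site $a$ and any family $G$,
$$\sum_{Y\text{ long or }a\in\square Y}e^{(\kappa+1)|Y|}\|G(Y)\|_j\le C\|G\|_{2\kappa}. \tag{32}$$
Indeed, such a polymer with $k$ blocks contains one of the $Ck^2$ blocks nearest to $a$.

**Proposition 6.** If $r\ge r_n$, then $j\le j_*$ applications of (21) turn the interaction into
$$\exp\Big(\sum_{1\le i\le j}\ \sum_{Y}e_i(Y)+\sum_XU_j(X)\Big).$$
The $e_i(Y)$ are real numbers indexed by $i$-polymers. The $U_j(X)$ have no constant term, and $U_j(X)=\mathbf W_j(X)^s$ for good $X$. Moreover,
$$\|U_j\|_{\kappa/2}+\|e_j\|_{2\kappa}\le C_n|\lambda|2^{-j},\qquad \|U_j\|_{\kappa/2}\le C'|\lambda|^{1/2}. \tag{33}$$
For short $X$, both $U_j(X)$ and $e_j(X)$ are determined gauge covariantly by $s$ and $A$ in $\square X$, independently of $N$.

*Proof.* Let $D_j$ be the restriction of $U_j$ to bad polymers. Perform the step $U_j\mapsto U_j'$, and let $e_{j+1}(Y)$ be the constant term of $U_j'(Y)$. By locality, $U_j'(Y)=\mathbf W_j'(Y)^s$ for good $Y$.

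To restore the required form, use
$$\sum_{X\text{ good}}\mathbf W_{j+1}(X)^s=\sum_Y\ \sum_{\substack{\emptyset\ne S\subset Y\\X(S)\text{ good}}}\big(\pi_S\mathbf W_j'(Y)\big)^s,$$
where $Y$ runs over planar polymers modulo $N\mathbb Z^2$.

If $Y$ is good, so is every $X(S)$. The inner sum is then exactly the non-constant part of $U_j'(Y)$. Otherwise the image $\bar Y$ of $Y$ in the torus is bad, and we subtract the inner sum from the non-constant part of $U_j'(\bar Y)$. This defines $D_{j+1}$ and preserves locality. The subtracted family has $\|\cdot\|_{2\kappa}$-norm at most $\|\mathbf W_j'\|_{2\kappa}$. The same rearrangement of the initial family defines $D_0$.

By (19), (26) and Proposition 5,
$$D_{j+1}(Y)=\sum_{X^+=Y}\big(\mathbb E_\Gamma D_j(X)(\mathsf p\eta+\zeta)\big)_{\text{non-constant}}+G_j(Y),$$
where $G_j$ is supported on bad polymers and $\|G_j\|_{2\kappa}\le C'(|\lambda|2^{-j}+\|D_j\|_\kappa^2)$.

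For $1\le R\le\infty$, put
$$d_j^R=\sup_x\sum_Xe^{\kappa|X|-{\rm dist}(x,X)/R}\,\|D_j(X)\|_j,\qquad n_R=1+\sup_x\sum_{a\in A}e^{-{\rm dist}(x,a)/R}.$$
Then $\|D_j\|_\kappa\le d_j^R$. Also $n_r\le C$ and $n_\infty\le n+1$.

Suppose $R\ge\ell_{j+1}$. Passing from $X$ to $X^+$ increases the distance weight by at most a factor $e^2$. If $a\in\square Y$, the distance weight of $Y$ is at most $e^{|Y|}e^{-{\rm dist}(x,a)/R}$. So (24) and (32) give
$$d_{j+1}^R\le\tfrac14d_j^R+C'n_R\big(|\lambda|2^{-j}+\|D_j\|_\kappa^2\big),\qquad d_0^R\le C'n_R|\lambda|. \tag{34}$$

We prove by induction that $\|D_j\|_\kappa^2\le|\lambda|2^{-j}$. If this holds at all earlier scales, then the steps so far are defined, and (34) gives
$$d_j^R\le C'n_R|\lambda|2^{-j}\qquad\text{for }R\ge\ell_j .$$
If $\ell_j\le r$, take $R=r$. The induction closes for small $\lambda$, independently of $n$. If $\ell_j>r$, take $R=\infty$. Since $2^{-j}<r^{-\theta}$, the induction closes for $r\ge r_n$. These bounds give (33). ∎

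## 8. Proof of the Theorem

Let $\mathcal G_s$ be the exponential in Proposition 6 at $j=j_*$. Thus
$$\Xi(s)=\int d\eta\;e^{\frac12\eta K_{t,s}\eta}\,\mathcal G_s .$$
Let $\tilde{\mathbb E}$ be the normalized Gaussian integral with operator $\tilde K$. For $m<0$, the $\psi_a$ are now Grassmann variables, treated as extra field components at the sites $a$. Write
$$\varepsilon(r)=r^{-\theta}(1+|m|r)^{-3}.$$

### 8.1 Scales beyond the correlation length

Continue the steps of Section 5 with $\tilde K$ in place of $K$. At each step remove the constants $e_{j+1}(Y)$, and make no other rearrangement.

By Lemma 2 and (20), $\|\mathsf p\|\le C(c_*L_*)^{-8}$ and $\|\Gamma\|\le C/|m|$. Starting from $|\cdot|_j$, the map $f\mapsto\eta(\mathsf pf)$ therefore has norm at most $Cc_*^{-8}L_*^{-15/2}$. The map $f\mapsto\zeta(f)$ has norm at most $C/(hc_*^{1/2})\le\frac14$.

Every $\eta$-dependent term contains the first factor at least once. So (19), with the summation in (26), gives
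$$\|U_{j+1}\|_{2\kappa}\le Cc_*^{-8}L_*^{-11/2}\|U_j\|_{\kappa/2}+CL_*^4\|U_j\|_{\kappa/2}^2\le L_*^{-4}\|U_j\|_{\kappa/2}. \tag{35}$$
This holds whenever $\|U_j\|_{\kappa/2}\le\epsilon_1$, for a fixed $\epsilon_1>0$. Also $\|e_{j+1}\|_{2\kappa}\le C'\|U_j\|_{\kappa/2}$. Combining with (33), at all scales
$$\|e_j\|_{2\kappa}\le C_n|\lambda|\,\varepsilon(\ell_j). \tag{36}$$

Stop when the torus has at most $L_*^2$ blocks. By (35), Lemma 2 and Gram's inequality, the remaining integral is $1+o(1)$ as $N\to\infty$. Long polymers have $|Y|>N/(4\ell_j)$. By (32) and (36), their constants also contribute $o(1)$ in total.

For short $Y$, the number $e_j(Y)$ depends on $s$ only through $A\cap\square Y$. Denote it by $e_j^{A\cap\square Y}(Y)$. We obtain
$$\tilde{\mathbb E}\,\mathcal G_s=\exp\big(f_N+\mathcal E(A)+o(1)\big),\qquad \mathcal E(A)=\sum_j\sum_{Y\subset\mathbb Z^2}\big(e_j^{A\cap\square Y}(Y)-e_j^\emptyset(Y)\big), \tag{37}$$
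where $f_N$ is independent of $A$ and $s$.

### 8.2 The normalization of the spin

Define
$$\mathfrak z_a=\sum_j\ \sum_{Y:\,a\in\square Y}\big(e_j^{\{a\}}(Y)-e_j^\emptyset(Y)\big).$$
The terms obey (36) with $n=2$, as one sees by adding a second point far away. Hence the series converges and is $O(\lambda)$.

Only polymers whose rectangle contains two points of $A$ contribute to $\mathcal E(A)-\sum_a\mathfrak z_a$. They have $|Y|\ge r/\ell_j$. By (32) and (36),
$$\Big|\mathcal E(A)-\sum_{a\in A}\mathfrak z_a\Big|\le C_n\sum_j\varepsilon(\ell_j)e^{-r/\ell_j}\le C_n\varepsilon(r). \tag{38}$$

The function $\mathcal G_s$ is obtained from the interaction by Gaussian convolutions that do not refer to blocks. So $\mathcal E$ is translation invariant, by (37). The terms with $j\le k$ in $\mathfrak z_a$ and in $\mathfrak z_{a+\ell_k}$ coincide. Therefore
$$2\mathfrak z_a=\lim_{k\to\infty}\mathcal E(\{a,a+\ell_k\})$$
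does not depend on $a$. Put $Z(\beta)=e^{\mathfrak z_a}$.

For fixed $j$ and $Y$, the corresponding term of $\mathfrak z_a$ comes from a critical step once $|m|$ is small, and is continuous at $m=0$. Dominated convergence shows that $Z$ has the same positive limit from both sides of $\beta_c$. Call this limit $Z(\beta_c)$.

### 8.3 Low temperature

If $m>0$, then $\Xi(s)=\operatorname{Pf}K_{t,s}\cdot\tilde{\mathbb E}\mathcal G_s$. The Pfaffian equals $1$ at $t=0$ and does not vanish for $0\le t<t_c$, by (2). It is therefore positive for every $s$.

Insert (37) and (38) into (7), and compare with (7) for the nearest-neighbour model. Letting $N\to\infty$ gives
$$\langle\sigma_A\rangle_\beta=Z^n\langle\sigma_A\rangle_b^0\,e^{O_n(\varepsilon(r))}.$$
Since $|m|\asymp|\beta-\beta_c|$, this is (1).

### 8.4 High temperature

Let $m<0$, and put $U=\sum_XU_{j_*}(X)$. Define
$$\mathcal I(s)=\int d\eta\;e^{\frac12\eta K_{t,s}\eta}\prod_{a\in A}\eta(o_a),\qquad H(w)=\frac{\tilde{\mathbb E}\big[e^{wU}\prod_{a}|m|^{1/2}\psi_a\big]}{\tilde{\mathbb E}\big[e^{wU}\big]} .$$
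Integrating the $\psi_a$ first gives $\operatorname{Pf}\tilde K=\pm|m|^{n/2}\mathcal I(s)$. It also gives, with the same sign in both identities,
$$\Xi(s)=\pm\,\mathcal I(s)H(1)\,\tilde{\mathbb E}\mathcal G_s,\qquad\operatorname{Pf}K_{t,s}=\pm\,\mathcal I(s)H(0). \tag{39}$$

To estimate $H$ for $A\neq\emptyset$, introduce external Grassmann variables $\vartheta_a$ of norm one, located at $a$ and unchanged by the steps. Run Section 8.1 starting from
$$wU+\varsigma|m|^{1/2}\sum_a\vartheta_a\psi_a .$$
Since $|m|\ell_{j_*}\le c_*L$, the second term has norm at most $\epsilon_1/2$ for a suitable constant $\varsigma=\varsigma(n)>0$. By (33), the first term has norm at most $\epsilon_1/2$ on a complex disc $|w|\le w_0$, where $w_0\ge\max(2,\,|m|^{-\theta}/C_n)$.

Estimate (35) still applies. The $\eta$-independent terms removed at each step are now even polynomials in the $\vartheta_a$. Each of their non-constant monomials involves two points of $A$, so it comes from a polymer with $|Y|\ge r/\ell_j$. Its total coefficient is therefore bounded by
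$$C_n\sum_{k\ge0}L_*^{-4k}e^{-r/\ell_{j_*+k+1}}+o(1)\le C_n(1+|m|r)^{-4}+o(1).$$
Exponentiate and take the coefficient of $\prod_a\vartheta_a$. This bounds $|H(w)|$ by an expression of the same form, uniformly for $|w|\le w_0$. The Schwarz lemma gives
$$|H(1)-H(0)|\le C_n|m|^\theta(1+|m|r)^{-4}+o(1)\le C_n\varepsilon(r)+o(1). \tag{40}$$

It remains to bound $\mathcal I(s)$. Let
$$\mathcal Z=\sum_{s\in\mathcal S(\emptyset)}\operatorname{Pf}K_{t,s}=4\sum_{\gamma\text{ even, trivial}}t^{|\gamma|}.$$
Each homology class has total weight at most that of the trivial class, because reversing the signs of ferromagnetic couplings cannot increase a partition function. Hence, for every $s$,
$$|\operatorname{Pf}K_{t,s}|\le\sum_{\gamma\text{ even}}t^{|\gamma|}\le\mathcal Z .$$

Expand $\mathcal I(s)$ in the edge terms. Each resulting integral factorizes over vertices. It vanishes unless the set $\partial\gamma$ of odd-degree vertices is $A$. The non-zero vertex factors have modulus $1$ outside $A$ and are bounded on $A$. The high-temperature expansion at inverse temperature $b^*$, where $\tanh b^*=t$, then gives
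$$|\mathcal I(s)|\le C^n\sum_{\partial\gamma=A}t^{|\gamma|}\le C^n\mathcal Z\,\langle\sigma_A\rangle^0_{b^*,N}. \tag{41}$$

By (37), the denominator in (7) is $e^{f_N}\mathcal Z(1+o(1))$. By (37)–(41), the numerator is
$$e^{f_N}\mathcal Z\,Z^ne^{O_n(\varepsilon(r))}\Big(\langle\sigma_A\rangle^0_{b,N}+O_n(\varepsilon(r))\,\langle\sigma_A\rangle^0_{b^*,N}+o(1)\Big).$$
Griffiths' inequality gives $\langle\sigma_A\rangle_b^0\le\langle\sigma_A\rangle_{b^*}^0$. Letting $N\to\infty$ proves (1) for $\beta<\beta_c$.

Finally, even nearest-neighbour correlations are continuous in the temperature. Letting $\beta\to\beta_c$ proves (1) at $\beta_c$. ∎

## 9. Proof of the Corollary

Let $x\to\infty$ in (1) with $A=\{0,x\}$. This gives $\mathsf M(\beta)=Z(\beta)\,\mathsf M^0(b(\beta))$. We have $\mathsf M^0(b)=0$ for $b\le\beta_c^0$, and $\mathsf M^0(b)=(1-\sinh^{-4}2b)^{1/8}$ for $b>\beta_c^0$ by [Y]. Part 1 follows, since $b'(\beta_c)>0$ and $Z$ is continuous at $\beta_c$.

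Parts 3 and 4 follow from (1) and the nearest-neighbour asymptotics. In part 3, the rescaled error is $O(\epsilon^\theta)$.

For part 2, put $\bar b=\max(b,b^*)$ and
$$d=\min\big({\rm dist}(0,x),\ \lceil(\bar b-\beta_c^0)^{-1}\rceil\big).$$
For $x\ne0$, the Griffiths and Messager–Miracle-Solé inequalities, together with the existence of the two-point scaling limit, give
$$\langle\sigma_0\sigma_x\rangle^0_{\bar b}\le\langle\sigma_0\sigma_{(0,d)}\rangle^0_{\beta_c^0+2/d}\le Cd^{-1/4}\le C\big(|x|^{-1/4}+|m|^{1/4}\big).$$
Now sum (1) over $x$. The terms with ${\rm dist}(0,x)<r_2$ contribute $O(1)$, so
$$|\chi(\beta)-Z^2\chi^0(b)|\le C'+C'\sum_{x\ne0}\frac{|x|^{-1/4}+|m|^{1/4}}{|x|^\theta(1+|m||x|)^3}\le C'|m|^{-7/4+\theta}.$$
The nearest-neighbour asymptotics $\chi^0(b)\sim C^0_\pm|b-\beta_c^0|^{-7/4}$ of [WMTB] give
$$C_\pm=Z(\beta_c)^2\,b'(\beta_c)^{-7/4}\,C_\pm^0 .$$
The prefactor is the same on both sides of $\beta_c$, so $C_+/C_-=C_+^0/C_-^0$. ∎
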